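\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\SU}{\mathrm{SU}}\newcommand{\su}{\mathfrak{su}}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\CS}{\operatorname{CS}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Op}{\operatorname{Op}}\newcommand{\WF}{\operatorname{WF}}
\newcommand{\sign}{\operatorname{sign}}\newcommand{\wall}{\operatorname{wall}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\hol}{\operatorname{hol}}

\begin{document}
\title{Holonomic skein modules and Witten's semiclassical formula}
\author{Claude}
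\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Witten's semiclassical formula for the $\SU(2)$ quantum invariants of closed 3-manifolds. Every Morse--Bott family of flat connections, reducible or not, contributes at large level with the predicted Chern--Simons phase, rho invariant and Reidemeister torsion. We treat the TQFT vector of a handlebody as a solution of the holonomic system given by its skein module, and identify the resulting Maslov index with the rho invariant by attaching handles.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper computes the leading coefficient which a flat connection contributes to the Witten--Reshetikhin--Turaev invariant $Z_r(M)$ of a closed oriented 3-manifold as $r\to\infty$.

Witten \cite{Wit89} introduced $Z_r(M)$ as a Chern--Simons path integral at level $k=r-2$, and Reshetikhin and Turaev \cite{RT} defined it combinatorially. Formal stationary phase expresses its asymptotics through three classical invariants of flat connections. This prediction, made precise in \cite{FG,Jef,Roz}, is the \emph{semiclassical approximation conjecture} \cite[Conj.~1.3]{AH}. It is separate from the asymptotic expansion conjecture, which concerns the shape of an expansion and leaves the coefficients undetermined. The recent paper \cite{A+} treats it as open even for Seifert fibred homology spheres.

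\subsection{Results}

We use the canonical framing and the normalisation $Z_r(S^1\times S^2)=1$. The simplest case of our result is Witten's original formula.

\begin{theorem}\label{thm:simple}
Let $M$ be an integral homology sphere such that $H^1(M;\ad x)=0$ for every irreducible $x:\pi_1M\to\SU(2)$. Then, summing over conjugacy classes of irreducibles,
\[
Z_r(M)=\frac12\sum_{[x]}e^{2\pi ik\CS(x)}\,e^{-i\pi\rho(x)/4}\sqrt{\tau(x)}+O(r^{-1}).
\]
\end{theorem}

Our main theorem applies to every 3-manifold. Put $h^i(x)=\dim H^i(M;\ad x)$ and $d(x)=\frac12(h^1(x)-h^0(x))$. For a framed link $L$ put $\hol_L(x)=\prod_i(-\tr x(L_i))$.

\begin{theorem}[Proved in Section \ref{sec:final}]\label{thm:main}
Let $L$ be a framed link, possibly empty, in a closed connected oriented 3-manifold $M$. Let $e$ be the maximum of $d$ over the components of $\Hom(\pi_1M,\SU(2))$ which are not clean. There are constants $a_{C,j}$ such that, for every $K\geq 1$,
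\begin{multline*}
Z_r(M,L)=\sum_{C\text{ clean}}e^{2\pi ik\CS(C)}\,e^{-i\pi\rho(C)/4}\Big(\frac r{2\pi^2}\Big)^{d(C)}\\
\times\Big(\int_{C/\SU(2)}\frac{\hol_L\,\sqrt\tau}{\vol(\mathrm{Stab})}+\sum_{0<j<K}a_{C,j}r^{-j}+O(r^{-K})\Big)+O(r^{e}).
\end{multline*}
The last term is absent when every component is clean.
\end{theorem}

We now explain the terms in this statement.

\paragraph{Clean components} A connected component $C$ of $\Hom(\pi_1M,\SU(2))$ is \textbf{clean} if it is a submanifold whose tangent space at each $x$ is the space of cocycles $Z^1(\pi_1M;\ad x)$, of dimension $2d(x)+3$. This is the Morse--Bott condition under which the formula is predicted. It allows reducible connections and jumping stabilisers. For the other components we prove only the stated upper bound.

\paragraph{The classical invariants} We set $\CS=\frac1{8\pi^2}\int\tr(A\,dA+\frac23A^3)\in\R/\Z$. The number $\rho(x)$ is the Atiyah--Patodi--Singer rho invariant of $\ad x$. The index theorem rewrites $e^{-i\pi\rho/4}$ as $e^{4\pi i\CS}$ times the spectral flow factor of \cite{FG}.

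We give $\su(2)$ the metric $\langle X,Y\rangle=-\frac12\tr XY$, so that $\vol\SU(2)=2\pi^2$. Write $|V|$ for the line of densities on $V$. The Euclidean densities on the cellular cochains of $\ad x$ define the torsion $\tau\in|H^0|^{-1}|H^1||H^2|^{-1}|H^3|$. Poincar\'e duality and the metric on $H^0\subset\su(2)$ make $\sqrt\tau$ a density on $H^1$. The integral is over the principal stratum, and the volume of a finite stabiliser is its order.

\paragraph{Related work}
The formula was known for special families. These include lens spaces and torus bundles \cite{Jef}, various Seifert manifolds \cite{Roz,Hik}, finite order mapping tori \cite{AH}, and many surgeries on the figure-eight knot \cite{CM}. For mapping tori with a twisted bundle see \cite{Ch,AP}. The paper \cite{A+} proves the existence of an expansion for Seifert homology spheres and announces the leading coefficients as future work; they follow from Corollary \ref{cor:seifert}.

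Jeffrey and Weitsman \cite{JW} obtained the semiclassical expression from half-densities on the two Lagrangians of a Heegaard splitting, without comparing it with $Z_r$. Charles and March\'e \cite{CM} used $q$-difference equations to show that certain knot states are Lagrangian states. Curve operators were studied semiclassically in \cite{MP,Det}.

\subsection{Methodology}

\paragraph{Holonomic modules} Jordan and Romaidis \cite{JR}, following \cite{GJS}, frame the boundary of a 3-manifold by gates and show, one handle at a time, that its skein module is holonomic over the boundary skein algebra. Their theorems concern generic $q$, so we use their idea rather than their statements. The handle-slide relations annihilate the TQFT vector of a handlebody at every level. They form a holonomic system of multiplicity one, which determines that vector microlocally up to a scalar.

\paragraph{A unitary substitute for a gate} We replace the gate by three marked points of large colour, joined by a tripod. This leaves $Z_r$ unchanged, but makes the phase space smooth and compact, and turns each handlebody into a smooth Lagrangian $\SU(2)^g$. The same geometry appears in Horton's symplectic instanton homology \cite{Hor}.

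\paragraph{The phase} Skein relations are defined over $\Z[A^{\pm1}]$. This forces the phase of each contribution to be a pure Maslov factor. Maslov indices are related to spectral flow in \cite{Yos}, but here we must pass through reducible connections, and we argue differently. The discrepancy between the Maslov index and the rho invariant is unchanged by flat handle attachments. It is therefore a homomorphism from the third homology of the discrete group $\SU(2)$ to $\Z/8$, and every such homomorphism is zero.

\subsection{Further directions}

\paragraph{Degenerate connections} Proposition \ref{prop:local} holds at every flat connection. It reduces the leading term of a degenerate component to a finite-dimensional oscillatory integral, which we do not evaluate.

\paragraph{Higher coefficients} We do not compare the $a_{C,j}$ with the invariants of perturbative Chern--Simons theory.

\subsection{Outline}
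Section \ref{sec:back} collects background. Section \ref{sec:calc} builds a semiclassical calculus from the skein algebra, and Section \ref{sec:hol} applies it to handlebodies. Section \ref{sec:pair} computes the Heegaard pairing up to a Maslov index. Section \ref{sec:phase} identifies that index and proves the main theorem.

\section{Background}\label{sec:back}

\noindent\textbf{Conventions:}
\begin{itemize}
\item We put $\hbar=\pi/r$, $h=i\hbar$, $A=-e^{h/2}$, $\eta=\sqrt{2/r}\,\sin\hbar$ and $\kappa=e^{3\pi i(r-2)/4r}$. Surgery on the $p$-framed unknot, oriented as the boundary of its trace, has
\begin{equation}\label{eq:lens}
Z_r=\kappa^{-\sign p}\sum_{j=1}^{r-1}\tfrac2r\sin^2(j\hbar)\,e^{ip(j^2-1)\hbar/2}.
\end{equation}
\item Families are indexed by pairs $(r,c)$, with $c$ even and $\theta=(c+1)\hbar$ in a small interval $\Theta$ about $\pi/2$. All geometric objects depend smoothly on $\theta\in\Theta$, and all estimates are uniform in $\theta$. We suppress $\theta$, and may shrink $\Theta$ finitely many times.
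\item A family is \textbf{tempered} if its norm is polynomially bounded in $r$, and \textbf{negligible} if its norm is $O(\hbar^\infty)$. We write $\approx$ for equality modulo negligible families.
\end{itemize}

\subsection{The skein TQFT}

Let $\Sigma$ be a closed oriented surface of genus $g\geq3$, and put $n=3g$. Fix a disc $B\subset\Sigma$ with three marked points coloured $c$, and let $\Sigma^\circ$ be the complement of these points. We use the following facts from \cite{BHMV} and \cite[Ch.~IV]{Tur}.

The TQFT space $V$ of the marked surface has a definite Hermitian form, which we take to be positive. The skein algebra of $\Sigma^\circ$ acts on $V$. A simple closed curve $\gamma$ acts by a self-adjoint operator $T_\gamma$ with eigenvalues among $-2\cos j\hbar$, $0<j<r$. A small loop around a marked point acts by $-2\cos\theta$. The Dehn twist $t_\gamma$ acts on the $j$-th eigenspace by $e^{\pm i(j^2-1)\hbar/2}$, and conjugation by $t_\gamma$ acts on skeins by twisting them.

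Let $H$ be a handlebody bounded by $\Sigma$. Join the marked points by a trivial tripod near $B$, and normalise the resulting vector to a unit vector $v=v_H$. For a second handlebody $H'$ we may take $v'=v_{H'}=tv$, where $t$ is a word in twists along curves in $\Sigma\setminus B$. In $M=-H\cup H'$ the two tripods form a theta graph in a ball, whose value cancels in the normalisation. Pushing $L$ into a collar of $\Sigma\setminus B$, we get
\begin{equation}\label{eq:pairing}
Z_r(M,L)=\kappa^{s}\eta^{1-g}\langle T_Lv',v\rangle,
\end{equation}
with $s\in\Z$ depending only on $H$ and the word.

For three handlebodies put $M_{ij}=-H_i\cup H_j$. Attach the three products $I\times H_i$ to $\Sigma\times(\text{triangle})$ to obtain a 4-manifold $X$ with $\partial X=M_{01}\sqcup M_{12}\sqcup-M_{02}$. If $v_1=tv_0$ and $v_2=t'v_1$, the framing anomaly for the words $t,t',t't$ is
\begin{equation}\label{eq:anomaly}
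s_{01}+s_{12}-s_{02}=-\sign X.
\end{equation}

\subsection{Character varieties}

Let $\mathcal S$ be the skein algebra of $\Sigma^\circ$ over the ring of entire functions of $h$ with real Taylor coefficients. It is generated by finitely many simple closed curves $\gamma_1,\dots,\gamma_m$ \cite{Bul}; we include among them the peripheral curves and all twist curves that we use. For any 3-manifold, the skein module modulo $h$ is the ring of the $\mathrm{SL}_2$-character scheme, with a loop $\gamma$ going to $-\tr\gamma$ \cite{PS}. We call the image of a skein its symbol. The rule $[a,b]=-h\{a,b\}+O(h^2)$ defines a multiple of Goldman's bracket \cite{BFK}.

Consider the characters of $\pi_1\Sigma^\circ$ whose three peripheral traces are $2\cos\theta$. None is reducible, since $\pm\theta\pm\theta\pm\theta\notin2\pi\Z$. They therefore form a smooth symplectic scheme of dimension $2n$ \cite{GHJW}. The functions $-\tr\gamma_i$ embed its real points as a closed submanifold $Y\subset\R^m$. The $\SU(2)$-characters form a compact open subset of $Y$. There the symplectic form is, up to a universal sign,
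\begin{equation}\label{eq:omega}
\omega(a,b)=\int_\Sigma\langle a\wedge b\rangle
\end{equation}
on compactly supported twisted 1-forms. The constant comes from $A-A^{-1}=-h+O(h^3)$. In Darboux coordinates we take $\{\xi_j,y_j\}=1$ and $\omega=\sum d\xi_j\wedge dy_j$.

Fix the representation $x_\theta$ of the thrice-punctured sphere group into $\SU(2)$ with these peripheral traces. It is irreducible and unique up to conjugation. Collapsing $\partial B$ and sending $x$ to the free product $x*x_\theta$ embeds
\[R=\Hom(\pi_1\Sigma,\SU(2))\]
in $Y$. Let $o\in R$ be the trivial representation, and $N$ the component of $Y$ containing it. A handlebody gives a Lagrangian $\Lambda=\Hom(\pi_1H,\SU(2))\cong\SU(2)^g$ in $N$, with $o\in\Lambda\subset R$. For a Heegaard splitting,
\[\Lambda\cap\Lambda'=\Hom(\pi_1M,\SU(2)),\qquad T_x\Lambda\cap T_x\Lambda'=Z^1(\pi_1M;\ad x).\]
In $T_xN$ the coboundaries $B^1(\pi_1\Sigma;\ad x)$ are isotropic, and their orthogonal is $Z^1(\pi_1\Sigma;\ad x)$. The reduction is $H^1(\Sigma;\ad x)$, with the form \eqref{eq:omega}.

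\begin{lemma}\label{lem:ann}
There are finitely many elements of $\mathcal S$ annihilating $v_H$ whose symbols generate the ideal of $\Lambda$ in $C^\infty(Y)$.
\end{lemma}
\begin{proof}
The complement of the tripod in $H$ is obtained from a thickening of $\Sigma^\circ$ by attaching $g$ 2-handles. Its skein module is therefore $\mathcal S/I$ for a left ideal $I$, and $Iv_H=0$. Modulo $h$, the ideal $I$ cuts out the character scheme of $F_g*F_2$. The peripheral equations fix the character of $F_2$ to be that of $x_\theta$. The result is the smooth reduced scheme $\mathrm{SL}_2^g$. A real character whose restriction to $F_2$ is that of $x_\theta$ is unitary, so the real locus is $\Lambda$. Hadamard's lemma finishes the proof.
\end{proof}

\begin{lemma}\label{lem:area}
The space $R$ is simply connected. Let $x\in\Lambda\cap\Lambda'$, and let $D$ be a disc in $R$ whose boundary runs from $o$ to $x$ in $\Lambda'$ and returns in $\Lambda$. Then, for a universal sign $\varepsilon_1$,
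\[\int_D\omega\equiv2\pi^2\varepsilon_1\CS(x)\pmod{2\pi^2}.\]
\end{lemma}
\begin{proof}
The product of commutators $\phi:\SU(2)^{2g}\to\SU(2)$ is a submersion off $R=\phi^{-1}(1)$. So $\phi^{-1}(-1)$ has codimension three and simply connected complement. Since $\tr\phi$ has no critical values in $(-2,2)$, this complement deforms into a regular neighbourhood of the semialgebraic set $R$. Hence $\pi_1R=1$.

Using a $C^1$-triangulation \cite{OS}, take $D$ piecewise $C^1$. Attach the boundary arcs times $H$ and $H'$ to $D\times\Sigma$. This gives $I\times M$, with a bundle that is flat along the fibres and has holonomy $o$ and $x$ at the two ends. Extend to a connection. The form $\tr F^2$ vanishes on the handlebody parts. On $D\times\Sigma$ it is $-2\,ds\,dt\,\tr(a_s\wedge a_t)$, where $a_s,a_t$ represent the tangent vectors of $D$. Stokes' theorem and \eqref{eq:omega} give the claim, as in \cite{KK}.
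\end{proof}

\subsection{Indices and signatures}

The \textbf{Leray index} $\mu(\tilde\ell,\tilde\ell')\in\Z$ is defined on pairs of points of the universal cover of a Lagrangian Grassmannian \cite{LV,CLM}. It is invariant under the universal cover of the symplectic group, additive in direct sums, and locally constant where $\dim(\ell\cap\ell')$ is constant. We normalise it to be $\sign S$ when $\ell=\{\xi=0\}$ and $\tilde\ell'$ is reached from $\tilde\ell$ along the graphs $\{\xi=t\,dS\}$, $0\le t\le1$, of a quadratic form $S$. Its coboundary is the Wall--Kashiwara index:
\begin{equation}\label{eq:leray}
\mu(\tilde\ell_0,\tilde\ell_1)+\mu(\tilde\ell_1,\tilde\ell_2)-\mu(\tilde\ell_0,\tilde\ell_2)=\wall(\ell_0,\ell_1,\ell_2).
\end{equation}
The right side is unchanged by reduction along an isotropic subspace common to the $\ell_i$.

If $x\in\Lambda_0\cap\Lambda_1\cap\Lambda_2$, then $x$ extends over $X$. Let $\sign_xX$ be the signature with coefficients in $\ad x$. Reduction to $H^1(\Sigma;\ad x)$ and Wall's theorem \cite{Wall} (see \cite{KL} for local coefficients) give, for a universal sign $\varepsilon_2$,
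\begin{equation}\label{eq:wall}
\wall(T_x\Lambda_0,T_x\Lambda_1,T_x\Lambda_2)=\varepsilon_2\sign_xX.
\end{equation}
By \cite{APS}, whenever $x$ extends over a compact oriented 4-manifold $W$,
\begin{equation}\label{eq:aps}
\rho(\partial W,x)=3\sign W-\sign_xW,\qquad \CS(\partial W,x)=0.
\end{equation}
For a non-flat extension the index density gains the term $4\,\mathrm{ch}_2(\ad)=-16c_2$. Hence $\rho+16\CS\in\Z$ for every flat connection.

Finally, we need a result from the theory of scissors congruences.

\begin{theorem}[{\cite{BBD}, \cite[Ch.~7 and 9]{Dup}}]\label{thm:div}
The third integral homology of $\SU(2)$, regarded as a discrete group, is $2$-divisible.
\end{theorem}

\section{A semiclassical calculus for the skein algebra}\label{sec:calc}

\subsection{Functions of curve operators}

We use ordered functions of operators, in the manner of \cite{KM}. Let $E^i_\lambda$ be the spectral projections of $T_i=T_{\gamma_i}$. For $F\in C^\infty(\R^l)$, an \textbf{ordered function} is an operator
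\[F(T_{i_1},\dots,T_{i_l})=\sum F(\lambda_1,\dots,\lambda_l)\,E^{i_1}_{\lambda_1}\cdots E^{i_l}_{\lambda_l}.\]
By Fourier inversion its norm is bounded by a constant times the $C^{l+1}$-norm of $F$ on $[-3,3]^l$. Extend $f\in C^\infty(Y)$ to $\tilde f\in C^\infty(\R^m)$ using a tubular retraction and a cutoff, and put $Q(f)=\tilde f(T_1,\dots,T_m)$.

\begin{lemma}\label{lem:expand}
Every ordered function has a norm asymptotic expansion $\sum_jh^jQ(f_j)$. Here $f_0(y)=F(y_{i_1},\dots,y_{i_l})$, and each $f_j$ is the restriction to $Y$ of a real differential operator applied to $F$. The remainders are bounded by continuous seminorms of $F$. Moreover $Q(1)\approx1$ and
\[[Q(f),Q(f')]=-hQ(\{f,f'\})+O(\hbar^2).\]
\end{lemma}
\begin{proof}
Write $\delta_1,\delta_2$ for divided differences. Then
\[\sum F(\lambda,\nu)[E^i_\lambda,E^j_\nu]=\sum(\delta_1\delta_2F)(\lambda,\lambda';\nu,\nu')\,E^i_\lambda E^j_\nu[T_i,T_j]E^j_{\nu'}E^i_{\lambda'},\]
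as one checks on products $F_1(\lambda)F_2(\nu)$. The commutator $[T_i,T_j]$ lies in $h\mathcal S$. So exchanging adjacent letters changes an ordered function by $h$ times a sum of ordered functions. Adjacent equal letters merge by restriction to the diagonal. Modulo such terms we reach $G(T_1,\dots,T_m)$ for some smooth $G$.

Let $g_j$ be real polynomial equations of $Y$: those of the character variety of $\pi_1\Sigma^\circ$, and the peripheral ones. Each $g_j(T_1,\dots,T_m)$ acts as an element of $h\mathcal S$. Taylor's formula along the normal segments gives
\[G=\widetilde{G|_Y}+\sum_jd_j(G)\,g_j,\]
where $d_j$ is real, linear and continuous. Each jet of $d_j(G)$ at a point of $Y$ depends on a finite jet of $G$ there. Thus the ordered function equals $Q(G|_Y)$ plus $h$ times a sum of ordered functions. Expand the scalar coefficients in $h$ and iterate. On the diagonal, divided differences are derivatives, so each $f_j$ is of the stated form.

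For $F=1$ all the remainders vanish near $Y$, so $Q(1)\approx1$. The commutator formula follows by moving each letter of $Q(f')$ past each letter of $Q(f)$.
\end{proof}

We define $Q$ on formal series in $h$ by asymptotic summation. A series $\sum h^ja_j$ is \textbf{real} if every $a_j$ is real-valued, and $a_0$ is its principal symbol. Elements of $\mathcal S$ have real expansions.

\begin{proposition}\label{prop:star}
There are orthogonal projections $\Pi$ of $V$ with $\Pi v_H\approx v_H$ for every $H$, which commute modulo negligible operators with ordered functions and Dehn twists. There is a star product $\star$, with an involution $*$, on $\mathcal W=C^\infty(N)[[h]]$ such that $Q$ is a unital $*$-homomorphism from $\mathcal W$ to operators on $\Pi V$ modulo negligible ones. Both $\star$ and $*$ preserve real series.
\end{proposition}
\begin{proof}
Products and adjoints of ordered functions are ordered functions. By Lemma \ref{lem:expand} they are expanded by real bidifferential and differential operators. In particular, functions with disjoint supports have negligible product. So $P=Q(1_N)$ and $P'=Q(1_{Y\setminus N})$ are complementary, central, self-adjoint idempotents modulo negligible operators. Let $\Pi\approx P$ be the spectral projection of $\frac12(P+P^*)$ for $(\frac12,\infty)$. The eigenvalues of $T_\gamma$ are spaced by at least a constant times $\hbar^2$, so $\Pi$ also commutes with $t_\gamma$ modulo negligible operators.

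By Lemma \ref{lem:ann}, $P'=\sum Q(f_j)P_j+hP''$ with $P_jv_H=0$ and $P''$ bounded and expandable. Hence $P'v_H\approx hP''P'v_H$, which forces $P'v_H\approx0$.

It remains to see that expansions supported on $N$ are unique, since associativity then follows. Fix $\theta_*\in\Theta$ and a sequence of indices with $r\to\infty$ and $\theta\to\theta_*$. The functions $f$ on $N$ at $\theta_*$ with $\|Q(f)\|\to0$ form an ideal. This ideal is invariant under Hamiltonian flows. Indeed, let $U_t=\exp(it\operatorname{Re}Q(f')/\hbar)$ for a real function $f'$ with flow $\psi_t$. The commutator formula shows that $U_t^{-1}Q(f\circ\psi_t^{-1})U_t$ has derivative $O(\hbar)$. Since $N$ is compact and connected, a nonzero such ideal contains $1_N$. This contradicts $Pv_H\approx v_H$.
\end{proof}

From now on we compress all operators to $\Pi V$.

On a Darboux ball, $\mathcal W$ is isomorphic by differential operators to the Moyal algebra, with product $\#$ \cite{GR}. The proof uses only the Poincar\'e lemma and works with parameters. Such isomorphisms, with a given classical limit, form a torsor under a pro-unipotent group. The finite group generated by $*$ and by conjugation in the real form therefore fixes one of them. So we may choose an isomorphism $\Phi$ which preserves both $*$ and reality. We write $\Op$ for Weyl quantisation on $L^2(\R^n)$, so that $\Op(\xi_j)=-h\,\partial/\partial y_j$.

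\subsection{Propagators}

A tempered family $u$ of vectors, or of operators into $\Pi V$, \textbf{vanishes at} $x\in N$ if $Q(a)u\approx0$ for some $a$ with $a_0(x)\neq0$. Such an $a$ is locally invertible, so then $Q(b)u\approx0$ for all $b$ supported near $x$. The remaining points form the closed set $\WF(u)$, which is empty only if $u\approx0$. We write ``$u\approx u'$ at $x$'' if $u-u'$ vanishes at $x$.

A \textbf{propagator} is the value $U=U_1$ of the solution of $\hbar\,\partial_tU_t=iQ(f_t)U_t$, $U_0=1$, for a smooth family of real $f_t\in\mathcal W$. Let $\psi$ be the time-one flow of the principal symbols. We call $U$ \textbf{based} if these symbols and their differentials vanish at $o$. Products and inverses of propagators are propagators.

Since $Q(f_t)-Q(f_t)^*=O(\hbar)$, the operators $U_t^{\pm1}$ are bounded. Solving the Heisenberg equation order by order and applying Duhamel's formula gives Egorov's theorem, as in \cite[Ch.~11]{Zw}:
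\begin{equation}\label{eq:egorov}
UQ(a)U^{-1}\approx Q(b),\qquad U^*Q(a)U\approx Q(\tilde a).
\end{equation}
Here $b_0=a_0\circ\psi^{-1}$, and $b$ is real if $a$ is. The symbol $\tilde a_0$ is $a_0\circ\psi$ times a positive function. Supports are transported by $\psi$ and $\psi^{-1}$ respectively. In particular $\WF(Uu)=\psi(\WF u)$.

\begin{lemma}\label{lem:twist}
For each word $t$ in twists along curves in $\Sigma\setminus B$, there is a based propagator $E$ with $tu\approx Eu$ at $o$ for all tempered $u$. It is a product of one factor for each letter.
\end{lemma}
\begin{proof}
The function $\frac12\arccos^2(-\lambda/2)$ on $[-2,0]$ extends to a smooth real function $F$ on $\R$. On the spectral subspace $T_\gamma\le0$ we have
\[t_\gamma=\exp\big(\pm i(F(T_\gamma)+h^2/2)/\hbar\big).\]
The right side is a propagator $E_\gamma$. It is based, because $-\tr\gamma$ takes its minimum $-2$ at $o$ and $F(-2)=0$. If $\chi$ is supported in $(-\infty,0)$ and $\chi(-2)=1$, then $\chi(T_\gamma)(t_\gamma-E_\gamma)\approx0$. So the claim holds for one letter. Based propagators preserve vanishing at $o$, and we conclude by induction.
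\end{proof}

\begin{lemma}\label{lem:loop}
Let $W$ be a propagator whose trajectory through $o$ is a loop bounding a disc $D$, and whose principal symbols vanish along this loop. Then
\[W\approx\exp\Big(\frac i\hbar\int_D\omega\Big)W'\]
with $W'$ based. Trivialise $TN$ over $D$. Then the linearised flows of $W$ and $W'$ starting at $o$ are homotopic paths of symplectic matrices, relative to their ends.
\end{lemma}
\begin{proof}
Represent $D$ by a smooth homotopy of based loops $\gamma_s(t)$, from the constant loop to the given one. Choose real Hamiltonians $f_{s,t}\in\mathcal W$ having $\gamma_s$ as a trajectory, with $f_{0,t}=0$ and $f_{1,t}=f_t$. This is an affine condition on differentials along the curves, so a partition of unity provides them. Let $W_s$ be their propagators.

By Duhamel's formula and \eqref{eq:egorov}, $\hbar\,\partial_sW_s\approx iQ(b_s)W_s$ with $b_s$ real. The principal symbol $b_{s,0}$ generates the isotopy of time-one maps. That isotopy fixes $o$, so $db_{s,0}(o)=0$. Also
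\[b_{s,0}(o)=\int_0^1(\partial_sf_{s,t,0})(\gamma_s(t))\,dt=\frac d{ds}\int_0^1f_{s,t,0}(\gamma_s(t))\,dt+\int_0^1\omega(\partial_s\gamma,\partial_t\gamma)\,dt,\]
by Hamilton's equations. Hence $\int_0^1b_{s,0}(o)\,ds=\int_D\omega$. Let $W'$ be the propagator of $b_s-b_{s,0}(o)$. The two-parameter family of linearised flows gives the homotopy.
\end{proof}

\section{Handlebodies as holonomic systems}\label{sec:hol}

Fix a handlebody $H$, and let $\mathcal I=\{a\in\mathcal W:Q(a)v\approx0\}$. This is a closed left ideal, and $ha\in\mathcal I$ implies $a\in\mathcal I$. By Lemma \ref{lem:ann}, every real function vanishing on $\Lambda$ is the principal symbol of a real element of $\mathcal I$. Propagators generated by such elements fix $v$ modulo negligible vectors. We call them \textbf{$H$-propagators}. Their flows preserve $\Lambda$ and act transitively on it. Since $\|v\|=1$, it follows that
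\[\WF(v)=\Lambda.\]
Thus $\mathcal W/\mathcal I$ is holonomic of multiplicity one along $\Lambda$.

\subsection{The local model}

Choose Darboux coordinates $z=(y,\xi)$ on a product ball $\Omega$ centred at $o$, with $\Lambda=\{\xi=0\}$, and an isomorphism $\Phi$ as above.

\begin{lemma}\label{lem:normal}
There is a real series $\alpha(y,h)$ with $\alpha_0>0$ such that the elements $\Phi^{-1}(\alpha\#\xi_j\#\alpha^{-1})$ annihilate $v$ on $\Omega$.
\end{lemma}
\begin{proof}
There are real annihilators with principal symbols $\xi_j$. Dividing by them repeatedly, using $f=f(y,0)+\sum f_j\xi_j$, we obtain annihilators $\xi_j-hb_j(y,h)$ with $b_j$ real. Their commutators $h^2(\partial_ib_j-\partial_jb_i)$ also annihilate $v$. They must vanish, since otherwise $v$ would vanish at a point of $\Lambda$. So $b_j=-\partial_j\log\alpha$ for some $\alpha$ as stated.
\end{proof}

We also write $\alpha$ for an asymptotic sum of this series, cut off away from $y=0$. For a based propagator $G$, let $\hat G$ be the propagator on $L^2(\R^n)$ of the symbols $\Phi(f_t)$, cut off away from $0$.

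\begin{proposition}\label{prop:model}
There is a tempered scalar $\lambda$ with the following property. For all based propagators $G_1,G_2$, and all $a$ supported sufficiently near $o$,
\[\langle Q(a)G_1v,G_2v\rangle\approx\lambda\,\langle\Op(\Phi a)\hat G_1\alpha,\hat G_2\alpha\rangle.\]
\end{proposition}
\begin{proof}
We construct an intertwiner from $L^2(\R^n)$, using $v$ as a cyclic vector. Put $\Phi'=\alpha^{-1}\#\Phi(\cdot)\#\alpha$. Choose real $Z=(X,\Xi)$ in $\mathcal W$ with $\Phi'(Z)=z$ on a slightly smaller ball. There the $\Xi_j$ annihilate $v$.

\emph{Coordinates.} Take $\epsilon$ small. Let $w=Q(\chi_0)v$, where $\chi_0=1$ for $|y|,|\xi|\le2\epsilon$ and $\chi_0$ is supported in $|y|,|\xi|<3\epsilon$. For $|p|\le\epsilon$ put $U(p)=\exp(ip\cdot Q(X)/\hbar)$. Its flow translates $\xi$ by $p$, so $\WF(U(p)w)\subset\{\xi=p\}$. Egorov's theorem and the commutation relations of $Z$ give, uniformly in $p$,
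\begin{align*}
-h\,\partial_{p_j}U(p)w&\approx Q(X_j)U(p)w,\\
Q(\Xi_j)U(p)w&\approx p_jU(p)w+U(p)Q(\Xi_j)w.
\end{align*}
The last term vanishes on $\{|y|<2\epsilon\}$. Let $\beta$ be supported in $|p|<\epsilon$ and equal to $1$ for $|p|\le\epsilon/2$. Define a tempered operator by
\[J'u=(2\pi\hbar)^{-n}\int\beta(p)\,\hat u(p)\,U(p)w\,dp,\qquad\hat u(p)=\int e^{-ip\cdot y/\hbar}u(y)\,dy.\]
The two identities and an integration by parts show that $Q(Z_j)J'\approx J'\Op(z_j)$ on $\Omega_1=\{|y|<\epsilon,\ |\xi|<\epsilon/2\}$.

\emph{General symbols.} For $\chi$ supported in $\Omega_1$ and $\zeta\in\R^{2n}$, put $\chi_\zeta=\chi\star\Phi'^{-1}(e^{i\zeta\cdot z})$. Its coefficients have seminorms of polynomial growth in $\zeta$, and $\partial_t\chi_{t\zeta}=\chi_{t\zeta}\star i\zeta\cdot Z$. Truncate the series at order $K$ and differentiate $Q(\chi_{t\zeta})J'\Op(e^{i(1-t)\zeta\cdot z})$ in $t$. This gives
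\[Q(\chi_\zeta)J'=Q(\chi)J'\Op(e^{i\zeta\cdot z})+O\big(\hbar^K(1+|\zeta|)^{K'}\big),\]
with $K'$ depending on $K$. Integrating against the Fourier transform of a test function $b$ yields $Q(\chi\star\Phi'^{-1}b)J'\approx Q(\chi)J'\Op(b)$.

Similarly, for $\zeta\in\R^n$ with $|\hbar\zeta|\le\epsilon$, differentiating $Q(\chi_{((1-t)\zeta,0)})U(t\hbar\zeta)$ shows that $Q(\chi)U(\hbar\zeta)=Q(\chi_{(\zeta,0)})$ up to an error of the same kind. Hence $J'u_0\approx v$ at $o$ for any fixed cutoff $u_0(y)$ equal to $1$ near $0$.

Now fix $\chi$ equal to $1$ near $o$, and put $J=Q(\chi)J'\alpha^{-1}$, with $\alpha^{-1}$ cut off. For $a$ supported near $o$ we have
\begin{equation}\label{eq:inter}
Q(a)J\approx J\Op(\Phi a),\qquad \Op(\Phi a)J^*\approx J^*Q(a),\qquad J\alpha\approx v\text{ at }o.
\end{equation}
The second relation is the adjoint of the first, since $\Phi$ preserves $*$.

\emph{Propagators.} Let $G=G_1$ be the endpoint of a based family $G_t$. Take $a$ supported so near $o$ that its transports under this family stay where \eqref{eq:inter} holds. By \eqref{eq:egorov} and \eqref{eq:inter}, the $t$-derivative of $Q(a)G_1G_t^{-1}J\hat G_t$ is negligible. Thus $GJ\approx J\hat G$ at $o$. In the same way $J^*G\approx\hat GJ^*$ at $0$.

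\emph{The adjoint.} By \eqref{eq:inter} and Lemma \ref{lem:normal}, all first derivatives of $\alpha^{-1}J^*v$ vanish microlocally near $0$. After a cutoff to small $\xi$, this function is therefore constant near $y=0$ up to $O(\hbar^\infty)$. So $J^*v\approx\bar\lambda\alpha$ at $0$, with $\lambda$ tempered. Finally,
\[\langle Q(a)G_1v,G_2v\rangle\approx\langle\Op(\Phi a)\hat G_1\alpha,J^*G_2v\rangle\approx\lambda\langle\Op(\Phi a)\hat G_1\alpha,\hat G_2\alpha\rangle.\qedhere\]
\end{proof}

\subsection{The limit measure}

\begin{lemma}\label{lem:haar}
The scalar $\lambda$ has an expansion in powers of $\hbar$ with positive constant term. For every $a\in\mathcal W$, the number $\langle Q(a)v,v\rangle$ tends to the integral of $a_0$ against the Haar probability measure of $\Lambda=\SU(2)^g$.
\end{lemma}
\begin{proof}
Let $a$ be supported near $x\in\Lambda$, and choose an $H$-propagator $U$ taking $o$ to $x$. Then
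\[\langle Q(a)v,v\rangle\approx\langle Q(\tilde a)v,v\rangle\approx\lambda\langle\Op(\Phi\tilde a)\alpha,\alpha\rangle.\]
The last pairing has an expansion whose leading term integrates $a_0$ against a smooth positive density on $\Lambda$. Summing over a partition of unity and using $\|v\|=1$ gives the first claim. It also shows that the limit is a smooth probability density $\nu$.

Handle slides of $H$ away from the tripod fix $v$ up to a phase and permute skeins. Symbols of skeins are dense in $C(\Lambda)$. So $\nu$ is invariant under the moves $x_i\mapsto x_ix_j$ on $\SU(2)^g$. As $g\geq3$, the $x_j$ with $j\ne i$ generically generate a dense subgroup. By continuity $\nu$ is invariant under right translation in each factor.
\end{proof}

\section{The Heegaard pairing}\label{sec:pair}

Let $v'=tv$, and let $E$ be the based propagator of Lemma \ref{lem:twist}. Fix a lift $\tilde\ell$ of $T_o\Lambda$. Since $v'\approx Ev$ at $o$, the linearised flow of $E$ carries $\tilde\ell$ to a lift $\tilde\ell'$ of $T_o\Lambda'$.

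For $x\in\Lambda\cap\Lambda'$ choose a disc $D$ as in Lemma \ref{lem:area}, and trivialise $TN$ over it. Continue $\tilde\ell$ and $\tilde\ell'$ as lifts of $T\Lambda$ and $T\Lambda'$ along the two boundary arcs. Let $\mu_x$ be the Leray index of the resulting lifts at $x$.

\subsection{The contribution of a flat connection}

We first recall the WKB method in the form we need.

\begin{lemma}\label{lem:wkb}
Let $\hat G$ be a based propagator on $L^2(\R^n)$ with real symbols and flow $\psi$. Let $\mu$ be the Leray index of the ends of a lift of the path $d\psi_t(\{\xi=0\})$. Let $\psi'$ be a symplectic germ at $0$ which preserves $\{\xi=0\}$ and sends $\psi(\{\xi=0\})$ to $\{\xi=dS\}$, with $S(0)=0$. There is a unitary $G'$ quantising $\psi'$ such that, at $0$,
\[G'\alpha\approx\beta(y,\hbar),\qquad G'\hat G\alpha\approx\beta'(y,\hbar)\,e^{iS/\hbar}.\]
The amplitudes have expansions in powers of $\hbar$, and
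\[\beta'_0(0)\,\overline{\beta_0(0)}\in\R_{>0}\cdot e^{i\pi(\mu-\sign S''(0))/4}.\]
\end{lemma}
\begin{proof}
The germ $\psi'$ is the flow of Hamiltonians vanishing to second order at $0$; let $G'$ be their propagator. Propagators are Fourier integral operators and preserve classical Lagrangian states \cite{GS,Zw}. The action along the constant trajectory at $0$ is zero. The principal symbol at $0$ evolves by the metaplectic lift of the linearised flow, multiplied by the exponential of $i$ times the integrated subprincipal Weyl symbol. A real series $f_0+hf_1+\cdots$ has subprincipal symbol $if_1$, so that exponential is positive. The metaplectic phase is given by the Leray index \cite{LV}.
\end{proof}

\begin{proposition}\label{prop:local}
Let $x\in\Lambda\cap\Lambda'$. Choose Darboux coordinates centred at $x$ with $\Lambda=\{\xi=0\}$, $\Lambda'=\{\xi=dS\}$ and $S(0)=0$. Write the Haar probability measures of $\Lambda,\Lambda'$ as $\nu\,dy$ and $\nu'\,dy$. For $a$ supported sufficiently near $x$,
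\[\langle Q(a)v',v\rangle\approx e^{2\pi ir\varepsilon_1\CS(x)}\int e^{iS(y)/\hbar}\,b(y,\hbar)\,dy.\]
Here $b\sim\sum\hbar^jb_j$ is supported near $0$, and $b_0(y)$ is $a_0(y,dS(y))$ times a smooth function whose value at $0$ is
\[\sqrt{\nu(0)\nu'(0)}\;e^{i\pi(\mu_x-\sign S''(0))/4}.\]
The class of $\mu_x$ modulo $8$ is independent of $D$.
\end{proposition}
\begin{proof}
Choose an $H$-propagator $U$ and an $H'$-propagator $U'$ taking $o$ to $x$. Since $\Lambda$ and $\Lambda'$ are simply connected Lagrangians, we may take their trajectories as the boundary arcs of $D$ without changing $\mu_x$ or the area. Apply Lemma \ref{lem:loop} to $W=U^{-1}U'$, after smoothing $D$ in $N$. With Lemmas \ref{lem:area} and \ref{lem:twist} it gives
\begin{equation}\label{eq:transport}
U^{-1}v'\approx Wv'\approx e^{2\pi ir\varepsilon_1\CS(x)}\,Gv\quad\text{at }o,\qquad G=W'E.
\end{equation}
By the last assertion of Lemma \ref{lem:loop}, the Leray index attached to $G$ in Lemma \ref{lem:wkb} is $\mu_x$.

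Let $U^*Q(a)U\approx Q(\tilde a)$, so that $\tilde a$ is supported near $o$. Proposition \ref{prop:model} gives
\begin{align*}
\langle Q(a)v',v\rangle&\approx e^{2\pi ir\varepsilon_1\CS(x)}\,\lambda\,\langle\Op(\Phi\tilde a)\hat G\alpha,\alpha\rangle,\\
\langle Q(a)v,v\rangle&\approx\lambda\,\langle\Op(\Phi\tilde a)\alpha,\alpha\rangle,\\
\langle Q(a)v',v'\rangle&\approx\lambda\,\langle\Op(\Phi\tilde a)\hat G\alpha,\hat G\alpha\rangle.
\end{align*}
By \eqref{eq:transport}, the flow of $U$ identifies the two model Lagrangians with the germs of $\Lambda,\Lambda'$ at $x$. Apply Lemma \ref{lem:wkb} with $\psi'$ the resulting change to the chosen coordinates.

The first line becomes the required integral. Its amplitude at $0$ is $a_0(x)\,q\,\beta'_0(0)\overline{\beta_0(0)}$ for some $q>0$. By Lemma \ref{lem:haar} for $H$ and $H'$, the other two lines give $q|\beta_0(0)|^2=\nu(0)$ and $q|\beta'_0(0)|^2=\nu'(0)$. This determines the modulus, and Lemma \ref{lem:wkb} gives the argument.

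Two discs with the same boundary give propagators with $G_1v\approx G_2v$ at $o$, by \eqref{eq:transport}. Apply Proposition \ref{prop:model} to the pairs $(G_1,G_2)$ and $(G_2,G_2)$. It shows that $\hat G_1\alpha$ and $\hat G_2\alpha$ have the same principal symbol at $0$. So the two indices agree modulo $8$.
\end{proof}

\subsection{Torsion}

Put $\zeta(x)=e^{i\pi(3s+\mu_x)/4}$, with $s$ as in \eqref{eq:pairing}. This is constant on each clean component, since $\dim(T_x\Lambda\cap T_x\Lambda')$ is constant there.

\begin{proposition}\label{prop:clean}
Theorem \ref{thm:main} holds with the factor $e^{2\pi ik\CS}e^{-i\pi\rho/4}$ replaced by $e^{2\pi ir\CS}\zeta$.
\end{proposition}
\begin{proof}
Write $T_L\approx Q(a)$, so that $a_0=\hol_L$ on $\Lambda\cap\Lambda'$. Split $a$ by a fine partition of unity. Pieces whose support misses $\Lambda$ or $\Lambda'$ contribute negligibly to \eqref{eq:pairing}. Proposition \ref{prop:local} applies to the others. The prefactor is
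\[\kappa^s\eta^{1-g}=e^{3\pi is/4}\,(2\pi\hbar)^{3(1-g)/2}\,(2\pi^2)^{g-1}\,\big(1+O(\hbar)\big),\]
where the last factor is a power series.

The Hessian $S''(0)$ has rank $3g-2d(x)-3$. Stationary phase in its nondegenerate directions shows that a piece centred at $x$ contributes $O(r^{d(x)})$. This accounts for the components which are not clean.

On a clean component $C$, Morse--Bott stationary phase gives a complete expansion. Its leading term integrates $a_0$ against a smooth density on $C$. That density is determined by the pairing, so we may evaluate it at each $x$ in the chart centred at $x$. The Gaussian integral cancels the factor $e^{-i\pi\sign S''(0)/4}$. The Haar probability measures are $(2\pi^2)^{-g}$ times the Riemannian ones. So the leading term is
\begin{equation}\label{eq:lead}
e^{2\pi ir\varepsilon_1\CS(C)}\,\zeta(C)\,(2\pi\hbar)^{-d(C)}\,\frac1{2\pi^2}\int_C\hol_L\,d\sigma.
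\end{equation}
Here the square of the density $\sigma$ is induced by the Riemannian densities on $\Lambda,\Lambda'$ and the Liouville density, through
\[0\to T_xC\to T_x\Lambda\oplus T_x\Lambda'\to T_xN\to T^*_xC\to0.\]

The groups $H^0$ and $B^1$ are the same for $\Sigma$, $H$, $H'$ and $M$. Give $B^1\cong\su(2)/H^0$ the quotient density, and reduce along $B^1$. The sequence becomes the Mayer--Vietoris sequence
\[0\to H^1(M)\to H^1(H)\oplus H^1(H')\to H^1(\Sigma)\to H^2(M)\to0.\]
The induced densities on $H^1(H)$ and $H^1(H')$ are the torsions of the handlebodies, computed from wedges of $g$ circles. By duality, the Liouville density on $H^1(\Sigma)$ is the torsion of $\Sigma$ \cite{Mil,Wit91}. The remaining parts of the Mayer--Vietoris sequence have determinant one. By multiplicativity of torsion, $\sigma$ is the product of the density on $B^1$ and $\sqrt\tau$. Integrating over orbits gives
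\[\frac1{2\pi^2}\int_C\hol_L\,d\sigma=\int_{C/\SU(2)}\frac{\hol_L\sqrt\tau}{\vol(\mathrm{Stab})}.\]
Note also that $2\pi\hbar=2\pi^2/r$.

The higher coefficients are so far smooth functions of $\theta$. Collect the terms $e^{2\pi ir\phi}r^jw_{\phi,j}(\theta)$ with a given phase $\phi\in\R/\Z$ and exponent $j>e$. Suppose that those with larger exponent are constant in $\theta$. Compare two choices of colour whose angles converge to $\theta_1$ and $\theta_2$. Since $Z_r$ does not depend on the colour,
\[\sum_\phi e^{2\pi ir\phi}\big(w_{\phi,j}(\theta_1)-w_{\phi,j}(\theta_2)\big)\to0.\]
So each difference is zero. By induction we may set $\theta=\pi/2$ in all coefficients.

It remains to fix $\varepsilon_1$. For $p=3$, Poisson summation in \eqref{eq:lens} gives a nonzero multiple of $r^{-1/2}e^{-2\pi ir/3}$ as leading term. The nontrivial flat connection extends over the trace of the surgery as a sum of two line bundles with $c_1^2=\frac13$. It thus has $\CS=-\frac13$. Comparison with \eqref{eq:lead} gives $\varepsilon_1=1$.
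\end{proof}

\section{The phase}\label{sec:phase}

Call a pair of handlebodies \textbf{elementary} if their union is a connected sum of $l\geq0$ copies of $S^1\times S^2$.

\subsection{The trivial connection}

\begin{lemma}\label{lem:trivial}
We have $\varepsilon_2=1$. For any $H,H'$, the word $t$ can be chosen so that $\zeta(o)=1$.
\end{lemma}
\begin{proof}
For an elementary pair, $\Lambda\cap\Lambda'=\SU(2)^l$ is connected and clean, and $Z_r=\eta^{1-l}>0$. So Proposition \ref{prop:clean} gives $\zeta=1$, for any word.

Since $\sign_oX=3\sign X$, equations \eqref{eq:anomaly}, \eqref{eq:leray} and \eqref{eq:wall} give
\[\zeta_{01}(o)\,\zeta_{12}(o)=\zeta_{02}(o)\,e^{3\pi i(\varepsilon_2-1)\sign X/4}.\]
Take three handlebodies which agree except on one handle, where their meridians meet pairwise once. All three pairs are elementary and $\sign X=\pm1$. Hence $\varepsilon_2=1$, and $\zeta(o)$ is multiplicative.

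Each Lickorish generator takes the standard handlebody to one forming an elementary pair with it. So $H$ and $H'$ are joined by a chain of twists in which consecutive handlebodies form elementary pairs. For this word $\zeta(o)=1$.
\end{proof}

For such a word $\zeta(x)=e^{i\pi m(x)/4}$, where
\[m(x)=\mu_x-\mu_o\in\Z/8.\]
This class does not depend on the lifts at $o$. It is thus a purely classical invariant of $(H,H',x)$.

\subsection{Handle attachments}

\begin{theorem}\label{thm:phase}
For every Heegaard splitting and every flat connection $x$, clean or not,
\[\delta:=m(x)+\rho(x)+16\CS(x)\]
vanishes in $\Z/8$.
\end{theorem}
\begin{proof}
\emph{Step 1: two properties.} The class $m$ is constant along paths in $\Lambda\cap\Lambda'$ on which $\dim Z^1$ is constant. In particular it is invariant under conjugation. For an elementary pair $m=0$. Also $\rho=\CS=0$ there, by \eqref{eq:aps} for a boundary sum of copies of $S^1\times B^3$. So $\delta=0$ for elementary pairs.

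If $x\in\Lambda_0\cap\Lambda_1\cap\Lambda_2$, choose a path from $o$ to $x$ in each $\Lambda_i$. Choose discs for the pairs $01$ and $12$, and use their union for the pair $02$. By \eqref{eq:leray}, \eqref{eq:wall} and Lemma \ref{lem:trivial},
\[m_{01}+m_{12}-m_{02}=\sign_xX-3\sign X.\]
Comparing with \eqref{eq:aps} gives
\begin{equation}\label{eq:cocycle}
\delta_{01}+\delta_{12}=\delta_{02}.
\end{equation}

\emph{Step 2: independence of the splitting.} Add a handle to $\Sigma$ next to $B$, and regard $R$ as the representations which are trivial on it. Over $R$, the tangent bundle of the new phase space is the orthogonal sum
\[TN\oplus\big(H^1(T^2;\R)\otimes\su(2)\big).\]
The summands are represented by forms supported off the handle and on it. The Lagrangians split accordingly, and are constant in the second summand. So $m$ is unchanged, both under stabilisation and under connected sum with $S^1\times S^2$ carrying the trivial representation.

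The definition of $m$ is natural under diffeomorphisms fixing $B$, and moving $B$ only conjugates $x$. By the Reidemeister--Singer theorem, $\delta$ is an invariant $\delta(M,x)$.

\emph{Step 3: 1-handles and 3-handles.} A flat 1-handle replaces $M$ by $M\#(S^1\times S^2)$, with some holonomy $y\in\SU(2)$ on the new generator. The space of cocycles is $Z^1(\pi_1M;\ad x)\oplus\su(2)$ for every $y$. So we may deform $y$ to $1$, and $m$ is unchanged by Step 2. The invariants $\rho$ and $\CS$ are unchanged by \eqref{eq:aps}. A non-separating 3-handle is the reverse operation.

\emph{Step 4: 2-handles.} A flat 2-handle is attached along a knot with trivial holonomy. Choose a splitting $(H_0,H_1)$ in which the knot is the core of a handle of $H_1$. The surgery replaces $H_1$ by a handlebody $H_2$ over which $x$ extends. The pair $(H_1,H_2)$ is elementary, so \eqref{eq:cocycle} shows that $\delta$ is unchanged.

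\emph{Step 5: connected sums.} Given splittings $(H_i,H_i')$ of $M_i$, apply \eqref{eq:cocycle} to
\[H_1\natural H_2,\qquad H_1'\natural H_2,\qquad H_1'\natural H_2'.\]
Together with Step 3 this gives $\delta(M_1\#M_2,x_1*x_2)=\delta(M_1,x_1)+\delta(M_2,x_2)$.

\emph{Step 6: conclusion.} In dimension three, oriented bordism agrees with integral homology. By Theorem \ref{thm:div}, $(M,x)$ is therefore flat cobordant to the connected sum of eight copies of some connected $(M_1,x_1)$. We may take the cobordism connected, and built from 1-, 2- and 3-handles with connected levels. Steps 3--5 give $\delta(M,x)=8\,\delta(M_1,x_1)=0$.
\end{proof}

\subsection{Proof of main theorem}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a Heegaard splitting of genus at least three, and a word as in Lemma \ref{lem:trivial}. By Theorem \ref{thm:phase},
\[e^{2\pi ir\CS(x)}\zeta(x)=e^{2\pi ir\CS(x)}e^{-i\pi(\rho(x)+16\CS(x))/4}=e^{2\pi ik\CS(x)}e^{-i\pi\rho(x)/4}.\]
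Substitute this in Proposition \ref{prop:clean}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Every component is a single orbit and is clean. An irreducible has $d=0$ and a stabiliser of order two. The only reducible is the trivial representation, with $d=-\frac32$.
\end{proof}

\begin{corollary}\label{cor:seifert}
For every Seifert fibred integral homology sphere, with any number of exceptional fibres, the formula of Theorem \ref{thm:main} holds without the term $O(r^e)$.
\end{corollary}
\begin{proof}
The trivial representation has $h^1=0$. By \cite{FS}, the irreducible characters form closed manifolds with tangent spaces $H^1(M;\ad x)$. So every component is clean.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{A+} J.E. Andersen, L. Han, Y. Li, W.E. Misteg\aa rd, D. Sauzin, S. Sun, \emph{A proof of Witten's asymptotic expansion conjecture for WRT invariants of Seifert fibered homology spheres}, arXiv:2510.10678.
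\bibitem{AH} J.E. Andersen, B. Himpel, \emph{The Witten--Reshetikhin--Turaev invariants of finite order mapping tori II}, Quantum Topol. 3 (2012).
\bibitem{AP} J.E. Andersen, W.E. Petersen, \emph{Asymptotic expansions of the Witten--Reshetikhin--Turaev invariants of mapping tori I}, arXiv:1803.09510.
\bibitem{APS} M. Atiyah, V. Patodi, I. Singer, \emph{Spectral asymmetry and Riemannian geometry I, II}, Math. Proc. Cambridge Philos. Soc. 77, 78 (1975).
\bibitem{BHMV} C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology 34 (1995).
\bibitem{BBD} M. B\"okstedt, M. Brun, J. Dupont, \emph{Homology of $O(n)$ and $O^1(1,n)$ made discrete: an application of edgewise subdivision}, J. Pure Appl. Algebra 123 (1998).
\bibitem{Bul} D. Bullock, \emph{A finite set of generators for the Kauffman bracket skein algebra}, Math. Z. 231 (1999).
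\bibitem{BFK} D. Bullock, C. Frohman, J. Kania-Bartoszy\'nska, \emph{Understanding the Kauffman bracket skein module}, J. Knot Theory Ramifications 8 (1999).
\bibitem{CLM} S. Cappell, R. Lee, E. Miller, \emph{On the Maslov index}, Comm. Pure Appl. Math. 47 (1994).
\bibitem{Ch} L. Charles, \emph{Asymptotic properties of the quantum representations of the mapping class group}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{CM} L. Charles, J. March\'e, \emph{Knot state asymptotics I, II}, Publ. Math. IH\'ES 121 (2015).
\bibitem{Det} R. Detcherry, \emph{Asymptotic formulas for curve operators in TQFT}, arXiv:1206.0887.
\bibitem{Dup} J. Dupont, \emph{Scissors congruences, group homology and characteristic classes}, World Scientific, 2001.
\bibitem{FS} R. Fintushel, R. Stern, \emph{Instanton homology of Seifert fibred homology three spheres}, Proc. London Math. Soc. 61 (1990).
\bibitem{FG} D. Freed, R. Gompf, \emph{Computer calculation of Witten's 3-manifold invariant}, Comm. Math. Phys. 141 (1991).
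\bibitem{GS} V. Guillemin, S. Sternberg, \emph{Semi-classical analysis}, International Press, 2013.
\bibitem{GJS} S. Gunningham, D. Jordan, P. Safronov, \emph{The finiteness conjecture for skein modules}, Invent. Math. 232 (2023).
\bibitem{GHJW} K. Guruprasad, J. Huebschmann, L. Jeffrey, A. Weinstein, \emph{Group systems, groupoids, and moduli spaces of parabolic bundles}, Duke Math. J. 89 (1997).
\bibitem{GR} S. Gutt, J. Rawnsley, \emph{Equivalence of star products on a symplectic manifold}, J. Geom. Phys. 29 (1999).
\bibitem{Hik} K. Hikami, \emph{On the quantum invariant for the Brieskorn homology spheres}, Internat. J. Math. 16 (2005).
\bibitem{Hor} H. Horton, \emph{A symplectic instanton homology via traceless character varieties}, arXiv:1611.09927.
\bibitem{Jef} L. Jeffrey, \emph{Chern--Simons--Witten invariants of lens spaces and torus bundles, and the semiclassical approximation}, Comm. Math. Phys. 147 (1992).
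\bibitem{JW} L. Jeffrey, J. Weitsman, \emph{Half density quantization of the moduli space of flat connections and Witten's semiclassical manifold invariants}, Topology 32 (1993).
\bibitem{JR} D. Jordan, I. Romaidis, \emph{Finiteness and holonomicity of skein modules}, arXiv preprint, 2025.
\bibitem{KM} M. Karasev, V. Maslov, \emph{Nonlinear Poisson brackets: geometry and quantization}, Amer. Math. Soc., 1993.
\bibitem{KK} P. Kirk, E. Klassen, \emph{Chern--Simons invariants of 3-manifolds and representation spaces of knot groups}, Math. Ann. 287 (1990).
\bibitem{KL} P. Kirk, M. Lesch, \emph{The $\eta$-invariant, Maslov index, and spectral flow for Dirac-type operators on manifolds with boundary}, Forum Math. 16 (2004).
\bibitem{LV} G. Lion, M. Vergne, \emph{The Weil representation, Maslov index and theta series}, Birkh\"auser, 1980.
\bibitem{MP} J. March\'e, T. Paul, \emph{Toeplitz operators in TQFT via skein theory}, Trans. Amer. Math. Soc. 367 (2015).
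\bibitem{Mil} J. Milnor, \emph{A duality theorem for Reidemeister torsion}, Ann. of Math. 76 (1962).
\bibitem{OS} T. Ohmoto, M. Shiota, \emph{$C^1$-triangulations of semialgebraic sets}, J. Topol. 10 (2017).
\bibitem{PS} J. Przytycki, A. Sikora, \emph{On skein algebras and $Sl_2(\mathbb C)$-character varieties}, Topology 39 (2000).
\bibitem{RT} N. Reshetikhin, V. Turaev, \emph{Invariants of 3-manifolds via link polynomials and quantum groups}, Invent. Math. 103 (1991).
\bibitem{Roz} L. Rozansky, \emph{A large $k$ asymptotics of Witten's invariant of Seifert manifolds}, Comm. Math. Phys. 171 (1995).
\bibitem{Tur} V. Turaev, \emph{Quantum invariants of knots and 3-manifolds}, de Gruyter, 1994.
\bibitem{Wall} C.T.C. Wall, \emph{Non-additivity of the signature}, Invent. Math. 7 (1969).
\bibitem{Wit89} E. Witten, \emph{Quantum field theory and the Jones polynomial}, Comm. Math. Phys. 121 (1989).
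\bibitem{Wit91} E. Witten, \emph{On quantum gauge theories in two dimensions}, Comm. Math. Phys. 141 (1991).
\bibitem{Yos} T. Yoshida, \emph{Floer homology and splittings of manifolds}, Ann. of Math. 134 (1991).
\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}
\end{document}
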